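\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HF}{\mathsf{HF}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{The converse of Kleiner's theorem fails for linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meyerovitch and Yadin conjectured that a finitely generated group is virtually nilpotent as soon as its harmonic functions of linear growth form a finite dimensional space, and they proved this for solvable groups. We show that the conjecture is false in general. We construct a Cayley graph of superpolynomial growth on which this space has dimension two. The dimension is still two for growth $O(|x|^{1.01})$, and it is infinite for quadratic growth.
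\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kleiner \cite{Kl}, adapting a method of Colding and Minicozzi \cite{CM}, showed that on a group of polynomial growth the harmonic functions of any given polynomial growth span a space of finite dimension. This was the analytic step in his proof of Gromov's theorem \cite{Gro}. Meyerovitch and Yadin proposed that the property characterizes these groups.

\begin{conj}[{\cite[Conjecture 1.1]{MY}}]\label{conj}
For a finitely generated group $\GG$ and a symmetric probability measure $\mu$ with finite generating support, the following conditions are equivalent.
\begin{enumerate}
\item $\GG$ is virtually nilpotent.
\item $\GG$ has polynomial growth.
\item $\dim\HF_k(\GG,\mu)<\infty$ for every $k$.
\item $\dim\HF_k(\GG,\mu)<\infty$ for some $k\ge1$.
\end{enumerate}
\end{conj}

Here $\HF_k$ is the space of harmonic functions that are $O(|x|^k)$. The content of the conjecture is the implication $(4)\Rightarrow(1)$. It holds for virtually solvable groups and for linear groups \cite{MY}, and Perl and Yadin \cite{PY} proved the analogue of $(4)\Leftrightarrow(2)$ for connected locally compact groups. A finite dimensional $\HF_k$ always consists of polynomials on a subgroup of finite index \cite{MPTY}. Tointon \cite{To} showed that the space of all harmonic functions is finite dimensional only on virtually cyclic groups.

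We give a counterexample to $(4)\Rightarrow(1)$, which is also a counterexample to $(4)\Rightarrow(3)$. The implication $(3)\Rightarrow(1)$ is not decided here.

\subsection{Notation}

Groups act on the right unless stated otherwise. If $(\GG,\mu)$ acts on a set, we regard the set as a graph and put $\Delta f(z)=\sum_s\mu(s)(f(zs)-f(z))$. A function has \textbf{growth $\beta$} if it is $O((1+d)^\beta)$, where $d$ is the distance to a base point. For a permutation $g$ acting on the left we write $(g-1)f(z)=f(gz)-f(z)$. An event holds \textbf{with overwhelming probability} (w.o.p.) if its complement has probability smaller than any negative power of the large parameter at hand.

A measure is \textbf{courteous} if it is symmetric, has generating support and has an exponential tail. We often use the following \textbf{restriction principle} \cite[Lemma 3.2 and Proposition 3.4]{MY}. If $\mu$ is courteous and $H\le\GG$ has finite index, then the hitting measure $\mu_H$ is courteous, and restriction is a bijection $\HF_k(\GG,\mu)\to\HF_k(H,\mu_H)$.

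Let $A_1,\dots,A_4$ be copies of $\mathrm{Alt}(5)$, let $S=\bigcup_i A_i\setminus\{1\}$, and write $t^a=ata^{-1}$. Our example will be a quotient of
\[
\Gamma=\big\langle\, t,A_1,A_2,A_3,A_4\ \big|\ [t,t^a]=1\text{ for } a\in S\,\big\rangle .
\]
From now on $\mu$ is uniform on $S\cup\{t^{\pm1}\}$, and word lengths refer to this set. Let $\pi:\Gamma\to\Z$ be the exponent sum of $t$, let $N=\ker\pi$, and put $n_a=t^{-1}t^a$. The group $N$ is generated by conjugates of the $A_i$, so it is perfect. Since $t^{-k}at^k=n_a^ka$, it is also generated by the finite set $S_N=S\cup\{n_a:a\in S\}$.

We fix $\alpha=1.01$. For a quotient $Q$ of $\Gamma$, let $\BB(Q)$ be the set of real harmonic functions on $Q$ with $|u(g)|\le|g|^\alpha$ for all $g$. We view it as a subset of $\BB(\Gamma)$, which is compact under pointwise convergence.

\subsection{Statement of main results}

\begin{thm}\label{thm:main}
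There are a finitely generated group $\GG$ that is not virtually nilpotent, a finite symmetric generating set of $\GG$ with uniform measure $\mu$, and an epimorphism $\pi:\GG\to\Z$ such that:
\begin{enumerate}
\item every harmonic function of growth $1.01$ is a linear combination of $1$ and $\pi$, and in particular $\dim\HF_1(\GG,\mu)=2$;
\item $\dim\HF_2(\GG,\mu)=\infty$.
\end{enumerate}
\end{thm}

\begin{cor}
Conjecture \ref{conj} is false. So is \cite[Conjecture 2.2]{MY}, according to which the spaces $\HF_k$, $k\ge1$, are all finite dimensional if one of them is.
\end{cor}

Theorem \ref{thm:main} is deduced from the following statement.

\begin{thm}\label{thm:quot}
The group $\Gamma$ has a quotient $\GG$ that is not virtually nilpotent, through which $\pi$ factors, into which $S$ injects, and which has the following properties.
\begin{enumerate}
\item[(a)] Every harmonic function $f$ of growth $\alpha$ satisfies $f(xa)=f(x)$ for all $x\in\GG$ and $a\in S$.
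\item[(b)] For each $a\in S$ we have $|n_a^k|\le k^{3/4}$ for infinitely many $k$.
\item[(c)] There are arbitrarily large finite $\GG$-sets on which $N$ is transitive.
\end{enumerate}
\end{thm}

The main work is in (a). An approximate form of (a) depends on only finitely many relations, so it suffices to prove it for a sequence of auxiliary virtually metabelian groups. By \cite{MY} these groups have many harmonic functions of linear growth, and we must show that all of them change very little along $S$.

An auxiliary group moves particles through a chain of long tubes, and consecutive tubes are joined by many thin necks. In Section \ref{sec:add} we show that a harmonic function of growth $\alpha$ is a sum of functions of single particles. Each summand is a voltage on the chain. Its current runs along the tubes through $t$-edges and is shared among the necks, so the drop across a neck edge is much smaller than the slope along the tubes (Section \ref{sec:junction}). Finally, one word can drive many particles along a tube at once. Hence the growth condition bounds the \emph{sum} of their slopes (Section \ref{sec:final}).

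Limits of iterated wreath products go back to Grigorchuk \cite{Gri}; see also Kassabov and Pak \cite{KP}. Amir and Kozma \cite{AK} controlled harmonic functions by designing a Schreier graph first and the group second, as we do. The use of high differences of the binomial distribution to handle infinite lamp groups is taken from Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}.

\section{Further research directions and open questions}

Our example leaves two forms of Conjecture \ref{conj} open.

\begin{ques}
Is there, for every $k$, a group of superpolynomial growth with $\dim\HF_k<\infty$? Can one group have this property for all $k$?
\end{ques}

\begin{ques}
Does Conjecture \ref{conj} hold for finitely presented groups?
\end{ques}

We have not optimized the exponent $1.01$, and we do not know how close to $2$ it can be taken. We also treat only one measure on $\GG$: the proof uses that certain coordinates are exact martingales for $\mu$.

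\section{Reduction to virtually metabelian groups}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:quot}]
Let $f$ be harmonic of growth $\alpha$, and put $w(x)=f(xt)-f(x)$. By (a), harmonicity says that $w(xt)=w(x)$. Hence $f(xt^k)=f(x)+kw(x)$ and $f(x(t^a)^k)=f(x)+kw(xa)$. Since $t$ and $t^a$ commute, $(j,k)\mapsto f(xt^j(t^a)^k)$ is affine in each variable. As $\alpha<2$, it is affine. Thus
\[
f(xn_a^k)=f(x)+k\,(w(xa)-w(x)),
\]
and (b) gives $w(xa)=w(x)$. So $w$ is constant and $f=f(1)+w\pi$. This proves (1).

In particular $\GG$ is Liouville, hence amenable \cite{KV}. Therefore the Schreier graphs in (c) are not expanders. Lifting eigenfunctions from them gives finitely valued functions $v_j$ on $\GG$ that are not $N$-invariant, with $\Delta v_j=-\epsilon_jv_j$ and $0<\epsilon_j\to0$. Translate and rescale so that $\max_{x\in\GG,\,s\in S_N}|v_j(xs)-v_j(x)|$ equals $1$ and is attained at $x=1$. After subtracting a combination of $\cos(\theta_j\pi)$ and $\sin(\theta_j\pi)$ with the same eigenvalue, we may also assume $v_j(1)=v_j(t)=0$. The eigenvalue equation along $\langle t\rangle$ now shows that the $v_j$ are locally uniformly bounded.

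A subsequential limit $f$ is harmonic, is not $N$-invariant, and changes by at most $1$ along $S_N$. The function $w(x)=f(xt)-f(x)$ is Lipschitz: along $t$ by harmonicity, and along $a\in S$ because $at=tn_aa$. So $f\in\HF_2$.

Suppose that $\dim\HF_2<\infty$. By \cite[Theorem 1.3 and Section 4]{MPTY}, on some subgroup $H$ of finite index, $f$ is a polynomial of degree at most $2$ and factors through a torsion-free nilpotent quotient. By (1) and the restriction principle, every homomorphism $H\to\R$ is a multiple of $\pi$. So this quotient is cyclic, and $f|_H$ is a quadratic polynomial in $\pi$. Being harmonic, it is affine in $\pi$. By the restriction principle so is $f$, a contradiction.
\end{proof}

\subsection{Frames}

The subgroup $V_i=\langle t^a:a\in A_i\rangle$ is abelian and normalized by $A_i$. Put $\Gamma_i=V_iA_i$. The element $z_i=\prod_{a\in A_i}t^a$ commutes with $A_i$, and $\pi(z_i)=60$. A \textbf{flat} is one of the abelian subgroups $V_i$ or $\langle z_i,b\rangle$, $b\in A_i$.

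Let $X$ be a $\Gamma$-set and $E$ a group. A map $\tau:X\to E$ is a \textbf{marking} if, for each $i$, it is constant on $V_i$-orbits and its values on any $\Gamma_i$-orbit commute. Then
\[
(x,e)t=(xt,e\tau(x)),\qquad (x,e)a=(xa,e)\quad(a\in S)
\]
defines an action of $\Gamma$ on $X\times E$. We call $e$ the \textbf{lamp}, and write $(x,e)g=(xg,e\tau(x,g))$. For $g=\prod_{a\in A_i}(t^a)^{k_a}\cdot b$ with $b\in A_i$ we have $\tau(x,g)=\prod_a\tau(xa)^{k_a}$. It follows that
\begin{equation}\label{eq:flat}
\text{if $g$ lies in a flat $F$, then $\tau(\cdot,g)$ is constant on $F$-orbits.}
\end{equation}

A \textbf{frame} is a finite $\Gamma$-set $Y$ with a marking $\tau:Y\to\Gamma$ such that:
\begin{enumerate}
\item[(F1)] the values of $\tau$ on any $\Gamma_i$-orbit lie in one flat, and $\pi\circ\tau$ is a constant $\lambda>0$;
\item[(F2)] $N$ is transitive on $Y$, and for all $y\in Y$ and $n\in N$ some element $n_{[y]}\in N$ acts on $Y\times\Gamma$ as right multiplication by $n$ on $\{y\}\times\Gamma$ and trivially elsewhere.
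\end{enumerate}
Let $\Gamma_Y$ be the quotient of $\Gamma$ that acts faithfully on $Y\times\Gamma$. The map $\pi$ factors through $\Gamma_Y$. Also $\Gamma_Y$ contains a copy of $N$, which maps onto $A_1*A_2$, so $\Gamma_Y$ is not virtually nilpotent.

By (F2), for $y,y'\in Y$ and $g\in\pi^{-1}(\lambda\Z)$ there is $h\in\Gamma$ with $yh=y'$ and $\tau(y,h)=g$. We can arrange that
\begin{equation}\label{eq:lift}
|h|\le C_Y(1+|g|),\qquad |n_{[y]}|\le C_Y|n| .
\end{equation}
Indeed, $\pi^{-1}(\lambda\Z)$ has finite index and is generated by $t^\lambda$ and a finite subset of $N$. In a word in these generators, replace $t^\lambda$ by a fixed lift that fixes $y$, and each letter $n'\in N$ by $n'_{[y]}$. If the word represents an element of $N$, the result acts trivially off $\{y\}\times\Gamma$.

For a frame $Y$ and any $\Gamma$-set $X$, let $Y\ltimes X$ be the set $Y\times X$ with the action $(y,x)g=(yg,x\tau(y,g))$.

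\begin{lem}\label{lem:compose}
If $\tau'$ is a marking of $X$, then $(y,x)\mapsto\tau'(x,\tau(y))$ is a marking of $Y\ltimes X$. If $X$ is a frame, then so is $Y\ltimes X$, and $\Gamma_{Y\ltimes X}$ is a quotient of $\Gamma_Y$.
\end{lem}

\begin{proof}
Along a $\Gamma_i$-orbit of $(y,x)$, the coordinate $x$ is moved only by elements of a single flat $F$, which contains $\tau(y)$. Along a $V_i$-orbit $\tau(y)$ is also constant. So the first claim follows from \eqref{eq:flat}, and (F1) follows because $F$ lies in some $\Gamma_{i'}$. For (F2) use $(n_{[x]})_{[y]}$. An element acting trivially on $Y\times\Gamma$ acts trivially on $Y\ltimes(X\times\Gamma)$.
\end{proof}

We build $\Gamma$-sets from the following pieces. A \textbf{link} is a set of five points on which one $A_i$ acts naturally. A \textbf{path} of length $D$ is a sequence of $D$ links, for $A_2$ and $A_3$ alternately, in which consecutive links share one point and the links are otherwise disjoint. Its \textbf{ends} are an unshared point of the first link and one of the last. A \textbf{pin} at a point $o_0$ is an $A_4$-link $\{o_0,\dots,o_4\}$ with four new points. A generator fixes every point on which its action is not specified.

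Let $\Omega_0$ be an $N$-set with a commuting free left action of a group $\Lambda_0$. We call the $\Lambda_0$-orbits \textbf{particles}. For $\gamma\in\Lambda_0$ and $\omega\in\Omega_0$, let $\gamma_\omega$ be the equivariant permutation that sends $\omega$ to $\gamma\omega$ and fixes the other particles pointwise. Put $N'=N\cap\langle t,A_1,A_2,A_3\rangle$.

\begin{lem}\label{lem:cycles}
Suppose that $A_4$ moves only the translates of one link $\{o_0,\dots,o_4\}$, which meets five particles. Suppose that $N'$ fixes $o_1,\dots,o_4$ and is transitive on the points of all other particles. Then the image of $N$ contains:
\begin{enumerate}
\item the equivariant $3$-cycle on any three points in different particles;
\item $\gamma_\omega(\gamma^{-1})_{\omega'}$, for $\gamma\in\Lambda_0$ and $\omega,\omega'$ in different particles;
\item $\gamma_\omega$, for $\gamma\in[\Lambda_0,\Lambda_0]$.
\end{enumerate}
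A $3$-cycle on points that can be reached from the link by elements of $N'$ of length at most $d$ has length $O(1+d)$.
\end{lem}

\begin{proof}
Conjugating $(o_1\,o_2\,o_0)$ by $g\in N'$ gives $(o_1\,o_2\,o_0g)$. Bounded products of these and of elements of $A_4$ give every $3$-cycle in (1), with the stated length. The product of $(\omega\,\omega''\,\omega')$ and the inverse of $(\gamma\omega\;\omega''\,\omega')$ is the element in (2). The commutator of $\gamma_\omega(\gamma^{-1})_{\omega'}$ and $\gamma'_\omega(\gamma'^{-1})_{\omega''}$ gives (3).
\end{proof}

An \textbf{itinerary} is a sequence $\tau_0,\dots,\tau_k$ in $\Gamma$ with $\tau_0=\tau_k=t^{60}$ and the following properties. Consecutive terms lie in a common flat. Each step $\tau_{j-1}^{-1}\tau_j$ lies in $S_N^{\pm1}\cup\{1\}$. Each element of $S_N$ occurs as a step at least three times. Itineraries exist: for $b\in A_i$ we can go from $t^{60}$ to $t^{60}n_b$, or to $z_i$ and then to $z_ib$, and we can retrace our steps. The terms of an itinerary generate $\pi^{-1}(60\Z)$.

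\subsection{Ramps}

\begin{lem}\label{lem:ramp}
For every $L\ge1$ there is a frame $X$ such that $|n_b^{60L^3}|\le CL^2$ in $\Gamma_X$ for all $b\in S$. The constant $C$ is absolute.
\end{lem}

\begin{proof}
Take an itinerary of length $k=O(L)$ that visits $t^{60}n_{b'}^L$ for each $b'\in S$. Using trivial steps, arrange that each of these elements, and $t^{60}$, occurs more than twice as often as there are non-trivial steps. Let $X$ be a path of length $k$ with a pin at its first end, and let $t$ act trivially on $X$. Mark the first end and the pin by $\tau_0$. For $j=1,\dots,k$ in turn, mark the unmarked points of the $j$-th link by $\tau_j$.

Property (F1) is clear. Lemma \ref{lem:cycles} applies to $X\times N$ with $\Lambda_0=N$, and it gives (F2) because $N$ is perfect. It also shows that every even permutation of $X$ is realized, with no change of lamps, by a word of length $O(L^2)$.

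We have $\tau(x,n_b)=\tau(x)^{-1}\tau(xb)$. On each link this is either trivial, or equal to a step at one point, to its inverse at another, and trivial at the rest. Steps in $S$ have order dividing $60$. Hence $n_b^{60L^3}$ is a product of at most $|S|$ elements of the following kind: the lamps on a set $X^+$ are multiplied by $n_{b'}^{60L^3}$, and those on a disjoint set $X^-$ of the same size by its inverse.

Choose an even permutation $\gamma$ sending $X^+$ to points marked $t^{60}n_{b'}^L$ and $X^-$ to points marked $t^{60}$. Choose an even permutation $\gamma'$ that does the opposite and has $\tau(x\gamma')=\tau(x\gamma)$ elsewhere. The element in question is $\gamma t^{60L^2}\gamma^{-1}\gamma't^{-60L^2}\gamma'^{-1}$, which has length $O(L^2)$.
\end{proof}

\subsection{Chains}\label{sec:chains}

Fix integers $T>W\ge2$ and put $D=W^3$. Let $K$ be the set $A_1$ with its right regular action, and let $i\mapsto i^*$ be left multiplication by a fixed involution. Choose $K_-$ with $K=K_-\sqcup K_-^*$, and distinct $i_0,i_1\in K_-$.

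For $j\in\Z$, \textbf{tube $j$} is the set $\{j\}\times K\times\Z/2T\Z$. Fixing the first two coordinates gives a \textbf{track}. The last coordinate is denoted by $c$. The group $A_1$ acts on $K$, and $t$ adds $1$ to $c$ on the tracks $i_0$ and $i_0^*$. The involutions
\[
\rho_l(j,i,c)=(2l-j,\ i^*,\ c+T),\qquad l=0,1,
\]
generate an infinite dihedral group $D_\infty$, which acts freely and commutes with $t$ and $A_1$.

The \textbf{base junction} consists of a pin at $(0,i_1,0)$ and $W$ paths of length $D$, called \textbf{necks}. The $m$-th neck, $1\le m\le W$, has ends $(0,i_1,m)$ and $(1,i_1,m)$, and its other points are new. The \textbf{chain} $P$ consists of all the tubes and one translate of the base junction for each element of $D_\infty$. It is a $\Gamma$-set: the elements of $V_1$ translate tracks, while $A_2,A_3,A_4$ move only fixed points of $t$.

Let $E=\langle e_j\ (j\in2\Z)\mid[e_j,e_{j+2}]=1\rangle$, with $\rho_le_j=e_{2l-j}$ and $\pi(e_j)=1$. Mark tube $0$ and the base junction by $e_0$. On tube $1$, mark the tracks in $K_-$ by $e_0$ and the others by $e_2$. Extend $D_\infty$-equivariantly. This is a marking of $P$, and $E\rtimes D_\infty$ acts freely on $P\times E$ from the left, commuting with $\Gamma$. Note that $A_2,A_3,A_4$ commute with $t$ on $P\times E$.

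The elements $(t^h)^{-1}t^{h'}\in N$, with $h,h'\in A_1$, fix all points of $P\times E$ off the tubes. Given a track $i$, we can choose them in two useful ways.
\begin{enumerate}
\item[(M1)] If $ih=i_1$ and $ih'=i_0$, the element moves the track one step without changing lamps.
\item[(M2)] If $ih=i_1$ and $ih'=i_1^*$, the element fixes this track of tube $1$ pointwise and multiplies its lamps by $e_0^{-1}e_2$.
\end{enumerate}
By (M1), every point of $P$ off the pins can be reached from $o_0$ without changing the lamp, and $t$ multiplies the lamp by $e_j$ on tube $j$ when $j$ is even. So Lemma \ref{lem:cycles} applies to $P\times\ker\pi$, with $\Lambda_0$ the kernel of $\pi$ in $E\rtimes D_\infty$.

Let $\Omega=P\times E^{\rm ab}$ be the quotient in which lamps commute. Any finite set of its relations can be built into a frame.

\begin{lem}\label{lem:close}
If a finite set $F\subset\Gamma$ acts trivially on $\Omega$, then there is a frame $X$ such that $F$ is trivial in $\Gamma_X$. Distinct elements of $S$ act differently on $X$.
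\end{lem}

\begin{proof}
Take an itinerary of length $k$ and a large integer $R$. Let $(\theta_j)_{j\in2\Z}$ be the sequence of period $R2^{k+2}$ that runs through the itinerary, making its $s$-th step between $j=R2^s$ and $j+2$, and is otherwise constant. Then $e_j\mapsto\theta_j$ defines a homomorphism $\theta:E\to\Gamma$. Let $X$ be $P$ modulo the period, marked through $\theta$. Then (F1) holds and $N$ is transitive.

From any point of $P$, a word in $F$ traces a closed path and records a word in boundedly many consecutive $e_j$, with all exponent sums zero. For large $R$, the sequence $\theta_j$ takes at most two values on these indices, and they commute. So $F$ is trivial in $\Gamma_X$.

It remains to produce the elements $n_{[x]}$. Let $\bar D$ be $D_\infty$ modulo the period, let $E_0=E\cap\ker\pi$, and fix $x\in X$. By Lemma \ref{lem:cycles}(3), for each $e\in[E_0,E_0]$ some element of $N$ multiplies the lamp at $dx$ by $\theta(de)$, for all $d\in\bar D$, and does nothing else. As $N$ is perfect, it suffices to show that the map $E_0\to N^{\bar D}$, $e\mapsto(\theta(de))_d$, is onto.

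For odd $l$ put $\delta_l=e_{l-1}^{-1}e_{l+1}$. Then $d\delta_l=\delta_{dl}^{\pm1}$, and $\theta(\delta_l)=1$ unless $l$ lies in $I=\{R2^s+1:1\le s\le k\}$ modulo the period. The non-zero differences of points of $I$ are distinct modulo the period. So a non-trivial element of $\bar D$ maps at most two points of $I$ into $I$. Each element of $S_N$ occurs as a step three times. Hence, for $d\ne d'$, the elements of $E_0$ with trivial $d'$-coordinate map onto $N$ in the $d$-coordinate. Iterated commutators of such elements, over all $d'\ne d$, are trivial in every coordinate except $d$. They generate $N$ in that coordinate, again because $N$ is perfect.
\end{proof}

\subsection{The reduction}

For a frame $Y$, let $H=H(Y,W,T)$ be the quotient of $\Gamma$ that acts faithfully on $Y\ltimes\Omega$. The remaining sections prove the following.

\begin{prop}\label{prop:key}
For every frame $Y$ and $\epsilon>0$ there are $W,T$ such that $|u(a)|\le\epsilon$ for all $u\in\BB(H)$ and $a\in S$.
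\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:quot} assuming Proposition \ref{prop:key}]
Let $Y_1$ be any frame given by Lemma \ref{lem:close}. Given $Y=Y_j$, apply Proposition \ref{prop:key} with $\epsilon=1/j$. By compactness of $\BB(\Gamma)$, there is a finite set $F\subset\ker(\Gamma\to H)$ such that $|u(a)|\le2/j$ for all $a\in S$ and all $u\in\BB(\Gamma/\langle\!\langle F\rangle\!\rangle)$. The elements $\tau(y,g)$, for $y\in Y$ and $g\in F$, act trivially on $\Omega$. Applying Lemma \ref{lem:close} to them gives a frame $Y'=Y\ltimes X$ such that $F$ is trivial in $\Gamma_{Y'}$.

Choose $k$ so that, for all $a\in S$, the element $n_a^{k/60}$ is defined and fixes $Y'$ pointwise. By (F1), each $\tau(y,n_a^k)$ is the $60$-th power of an element of $N$ lying in a flat. So it is a product of commuting elements $n_b^{\pm1}$. Put $Y_{j+1}=Y'\ltimes X'$, where $X'$ comes from Lemma \ref{lem:ramp}. By \eqref{eq:lift}, $|n_a^{60kL^3}|\le C_{Y'}L^2$ in $\Gamma_{Y_{j+1}}$. Choose $L\ge j$ so large that this is at most $(60kL^3)^{3/4}$.

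Let $\GG$ be the direct limit of $\Gamma_{Y_1}\to\Gamma_{Y_2}\to\cdots$. If $\GG$ were virtually nilpotent it would be finitely presented, hence equal to some $\Gamma_{Y_j}$, which is impossible. Property (b) holds by construction, and the sets $Y_j$ give (c). Every $u\in\BB(\GG)$ vanishes on $S$. If $f$ is real and harmonic of growth $\alpha$, then $f(x\,\cdot)-f(x)$ is a multiple of an element of $\BB(\GG)$. This gives (a).
\end{proof}

\section{Random walk estimates}

\subsection{Standard lemmas}

Let $\mathsf P$ be a Markov kernel on a countable set, and $g$ a permutation commuting with $\mathsf P$. Suppose that $\mathsf P(z,\cdot)\ge p(\delta_z+\delta_{gz})$ for all $z$ in a $g$-invariant set $U$, where $p>0$. We realize the chain so that each step from $U$ is, with probability $2p$, a \textbf{toss}: a move to $z$ or $gz$ decided by a fair coin.

\begin{lem}\label{lem:smooth}
Let $\vartheta$ be a fixed time, or the finite exit time of a $g$-invariant set. Let $\ell$ be the number of tosses before $\vartheta$. For bounded $F$, the function $f(z)=\E_zF(X_\vartheta)$ satisfies
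\[
|(g-1)^mf(z)|\le C_m\|F\|_\infty\,\E_z(1+\ell)^{-m/2}.
\]
Suppose that $(g',U')$ is a second such pair, that $g$ and $g'$ commute, and that both preserve all the sets involved. Then the same bound holds for $(g-1)^m(g'-1)^mf$, with $\ell$ counting tosses of both kinds.
\end{lem}

\begin{proof}
Given everything except the coins, $X_\vartheta=g^\beta Z$, where $Z$ is determined and $\beta$ is binomial$(\ell,\frac12)$. Starting from $g^jz$ replaces $\beta$ by $\beta+j$. The $m$-th difference of the binomial distribution has $\ell^1$ norm $O((1+\ell)^{-m/2})$. For two permutations the two binomial variables are conditionally independent.
\end{proof}

We apply this to harmonic functions of polynomial growth by restricting them to a set that contains $X_\vartheta$ w.o.p. The remainder contributes a negligible error. To get the lower bound on $\mathsf P$ we may replace $\mathsf P$ by a power.

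\begin{cor}\label{cor:smooth}
Suppose that the chain lives on a graph and its steps have a uniform exponential tail.
\begin{enumerate}
\item If $U$ is the whole space and $f$ is harmonic of polynomial growth, then $(g-1)^mf=0$ for large $m$.
\item On a virtually abelian group with a courteous measure, a harmonic function of growth $\beta<2$ is affine on every abelian subgroup of finite index.
\item Suppose that the chain modulo $g$ projects onto a symmetric irreducible chain $Z_n$, that $U$ contains the fibre over a point $o$, and that $Z_n$ lies with probability $\frac12$ in a set of size $O(\sqrt n)$. Then the hitting time of $o$ has tail $O(n^{-1/2})$, and harmonic functions of growth $\alpha-1$ are $g$-invariant.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $\vartheta=n\to\infty$ and note that $\ell\ge pn$ w.o.p. For (2), apply (1) on the abelian subgroup to see that the restriction is a polynomial. In (3), Cauchy--Schwarz gives $\PP_o[Z_{2n}=o]\ge\kappa n^{-1/2}$ for some $\kappa>0$. The last-exit decomposition gives the tail bound for the return time, and irreducibility gives it from any starting point. Hence $\PP[\ell\le k]=O(k/\sqrt n)$ at time $n$, for $k\ge1$, and $\E(1+\ell)^{-1/2}=O(n^{-1/4})$. Use Lemma \ref{lem:smooth} with $m=1$ on the ball of radius $n^2$.
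\end{proof}

\begin{lem}\label{lem:poisson}
Suppose that $\Z$ acts freely, with finitely many orbits, by automorphisms of a connected Schreier graph of $\Gamma$. Then $\Delta$ is surjective on functions of polynomial growth, and its kernel there has dimension two.
\end{lem}

\begin{proof}
The hitting time of a fixed orbit has an exponential tail. Solving the Dirichlet problem off that orbit reduces the equation to $\nu*F-F=\varrho$ on $\Z$, with $\nu$ courteous. We have $1-\hat\nu(\theta)=(2-2\cos\theta)m(\theta)$, where $m$ is analytic and has no real zeros. Convolution with the sequence whose transform is $m$ is therefore invertible on sequences of polynomial growth. This leaves the second difference operator, for which the claim is clear.
\end{proof}

We also use a standard inequality for effective resistances $\mathcal R$ in a network \cite[Chapter 2]{LP}:
\begin{equation}\label{eq:res}
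\PP_q[\text{the walk hits }Z\text{ before }Z']\le \mathcal R(q,Z')/\mathcal R(q,Z).
\end{equation}

\subsection{A specific lemma}

\begin{lem}\label{lem:walls}
Let $(\sigma_k,\sigma'_k)$ be a symmetric random walk on a subgroup of finite index in $\Z^2$. Assume that the steps generate this subgroup, have an exponential tail, vanish with positive probability, and have uncorrelated coordinates. Then, from any starting point,
\[
\PP\big[\#\{k\le 2n:\sigma_k\sigma'_k=0\}\le n^{0.005}\big]=O(n^{-0.95}).
\]
\end{lem}

\begin{proof}
Put $M=n^{0.01}$, $R=n^{0.49}$, $B=\lceil\log^2n\rceil$ and $\Psi=(M+|\sigma|)^{0.99}(M+|\sigma'|)^{0.99}$. One step multiplies the expectation of $\Psi$ by at most $1+C/M$.

If $|\sigma|,|\sigma'|>B$, the factor is at most $1+n^{-2}$ for large $n$. To see this, expand to second order, neglecting steps longer than $B$. The linear terms and the mixed term have mean zero. The two pure quadratic terms are negative, and they dominate the cubic error.

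Let $\vartheta$ be the first time at which $|\sigma|,|\sigma'|\ge R$. By the central limit theorem on successive blocks of about $R^2$ steps, $\vartheta\le n$ w.o.p. Let $J$ count the times before $\vartheta\wedge n$ at which $\min(|\sigma|,|\sigma'|)\le B$. Optional stopping gives $\E[\Psi_{\vartheta\wedge n}e^{-CJ/M}]\le CM^{1.98}$. Hence
\[
\PP[J\le M,\ \vartheta\le n]\le C(M/R)^{1.98}=O(n^{-0.95}).
\]
If a coordinate is at most $B$ in absolute value, it vanishes $B^2$ steps later with probability at least $\kappa/B$, by the local limit theorem. On $\{J>M\}$ there are at least $M/(2B^2)$ disjoint trials of this kind, and w.o.p. more than $M^{1/2}$ of them succeed.
\end{proof}

\section{Harmonic functions are sums over particles}\label{sec:add}

In this section $Y,W,T$ are fixed, and constants may depend on them. The group $\Lambda=E^{\rm ab}\rtimes D_\infty$ acts freely on $Y\ltimes\Omega$, commuting with $H$. Its orbits, the particles, form a finite set $\mathcal X$. In each $x\in\mathcal X$ choose a point $\tilde x$ with trivial lamp, taking it over the base junction whenever possible. All these points lie in one $H$-orbit $\cO$.

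\begin{prop}\label{prop:add}
If $u$ is harmonic of growth $\alpha$ on $H$, then there are harmonic functions $u_x$ on $\cO$ such that
\[
u(h)=\sum_{x\in\mathcal X}u_x(\tilde xh)\qquad(h\in H).
\]
\end{prop}

\subsection{Preliminary lemmas}

The group $\Lambda_0=\Lambda\cap\ker\pi$ is generated by $\rho_0,\rho_1$ and $e_0^{-1}e_2$, and $\rho_1$ inverts the last element. So $\Lambda'=[\Lambda_0,\Lambda_0]$ has finite index in $\Lambda_0$. By Lemma \ref{lem:cycles} and (F2), $H$ contains a copy $N_x$ of $\Lambda'$ acting on the particle $x$ alone. Let $M_x\le N_x$ correspond to $\Lambda'\cap E^{\rm ab}$, so that $N_x/M_x\cong\Z$.

Let $H^\circ$ consist of the $h\in H$ that send each $\tilde x$ to its translate by an element $(\omega_x(h),\sigma_x(h))$ of $E^{\rm ab}\rtimes\Z$, where $\Z<D_\infty$ is the group of translations. It is a normal subgroup of finite index. Let $\nu$ be its hitting measure, and $X_n$ the $\nu$-random walk with steps $\xi_k$.

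\begin{lem}\label{lem:speed}
We have $|X_n|\le n^{0.8}$ w.o.p. For $x\ne x'$, the homomorphisms $\sigma_x$ and $\sigma_{x'}$ are non-zero and uncorrelated under $\nu$.
\end{lem}

\begin{proof}
The group $H^\circ$ has finite index in $\{(\gamma_x)\in\Lambda^{\mathcal X}:\pi(\gamma_x)\text{ does not depend on }x\}$. That group is generated by the diagonal element $e_0$ and by $D_\infty$ in each coordinate. Spelling out one coordinate at a time by the usual lamplighter word gives
\begin{equation}\label{eq:length}
|h|\le C\sum_x\big(R_x+\|\omega_x(h)\|_1\big),
\end{equation}
where $R_x$ bounds $|\sigma_x(h)|$ and the support of $\omega_x(h)$. For $h=X_n$ we can take $R_x=n^{0.51}$ w.o.p. By Cauchy--Schwarz it suffices to show that $\|\omega_x(X_n)\|_2\le n^{0.51}$ w.o.p.

We use the forward--backward decomposition, as in \cite{NPSS}. The map $\omega=\omega_x$ is a cocycle for the shift action on $\ell^2$. With $v=\E\,\omega(\xi_1)$,
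\[
2\omega(X_n)=\sum_{k=1}^nX_{k-1}(\omega(\xi_k)-v)-\sum_{k=1}^nX_k(\omega(\xi_k^{-1})-v)+v-X_nv .
\]
The first sum is a martingale. The norm of the second has the same law as the norm of the first, by time reversal. Burkholder's inequality bounds the $p$-th moments by $C_pn^{p/2}$.

Since $N_x\le H^\circ$, we have $\sigma_x\ne0$. Let $\tilde\sigma_x$ be its harmonic extension to $H$. Then $\tilde\sigma_x(hg)=\sigma_x(h)+\tilde\sigma_x(g)$ for $h\in H^\circ$. Before returning to $H^\circ$, the $\mu$-walk visits each coset once on average. So optional stopping gives
\[
\int\sigma_x\sigma_{x'}\,d\nu=\sum_{g\in H^\circ\backslash H}\sum_s\mu(s)\,(\tilde\sigma_x(gs)-\tilde\sigma_x(g))\,(\tilde\sigma_{x'}(gs)-\tilde\sigma_{x'}(g)).
\]
By Lemma \ref{lem:cycles}(2), some element of $H$ applies a reflection to $x$ and to a third particle, and fixes all other particles pointwise. Up to additive constants, left translation by this element negates $\tilde\sigma_x$ and preserves $\tilde\sigma_{x'}$. So the sum equals its own negative.
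\end{proof}

If $g\in M_x$ and $\sigma_x(h)=0$, then $gh=hg$. So left multiplication by $g$ satisfies the hypothesis of Lemma \ref{lem:smooth} for a power of $\nu$, with $U=\ker\sigma_x$.

\begin{lem}\label{lem:descent}
Let $v$ be harmonic of growth $\alpha$ on $H$, and let $g,g'\in H$ commute. If $(g-1)^m(g'-1)v=0$, then $(g-1)(g'-1)v=0$.
\end{lem}

\begin{proof}
First, harmonic functions of growth $\alpha-1$ on $H$ are constant. Indeed, on $H^\circ$ they are invariant under every $M_x$, by Corollary \ref{cor:smooth}(3). The quotient $H^\circ/\prod M_x$ has a finite commutator subgroup, so Corollary \ref{cor:smooth}(2) applies.

Let $v'=(g'-1)v$. The polynomial $k\mapsto v'(g^kh)$ has growth $\alpha$, so it is affine. Taking $k=|h|+1$ shows that its slope $(g-1)v'(h)$ has growth $\alpha-1$ in $h$. So the slope is a constant $\beta$. Then $v(g^kg'^k)-v(g^k)-v(g'^k)+v(1)=\beta k^2$, which forces $\beta=0$.
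\end{proof}

\subsection{Separating the particles}

\begin{proof}[Proof of Proposition \ref{prop:add}]
{\bf Step I: two particles.} We claim that
\begin{equation}\label{eq:two}
(g-1)(g'-1)u=0\qquad\text{for }g\in N_x,\ g'\in N_{x'},\ x\ne x'.
\end{equation}
Suppose first that $g\in M_x$ and $g'\in M_{x'}$. By Lemma \ref{lem:walls}, there are at least $n^{0.004}$ tosses by time $2n+1$, except with probability $O(n^{-0.95})$. By Lemmas \ref{lem:smooth} and \ref{lem:speed}, at each point of $H^\circ$,
\[
|(g-1)^m(g'-1)^mu|\le Cn^{0.8\alpha}\big(n^{-0.95}+n^{-0.002m}\big)+o(1).
\]
For large $m$ this tends to $0$. By the restriction principle $(g-1)^m(g'-1)^mu=0$ on $H$. Two applications of Lemma \ref{lem:descent} give \eqref{eq:two}.

Now let $g\in N_x$ be such that $(g-1)u$ is $M_{x'}$-invariant. Every $g'\in N_{x'}$ is central in $H^\circ/M_{x'}$, so $(g'-1)^m(g-1)u=0$ for large $m$, by Corollary \ref{cor:smooth}(1). Lemma \ref{lem:descent} gives \eqref{eq:two} for this $g$. This covers $g\in M_x$ and $g'\in N_{x'}$. Exchanging $x$ and $x'$ shows that $(g-1)u$ is $M_{x'}$-invariant for every $g\in N_x$, and the claim follows.

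{\bf Step II: one particle.} Let $g\in N_x$ and $v_g=(g-1)u$. We claim that $v_g(h)$ depends only on $\tilde xh$. By Step I, $v_g$ is invariant under $\Sigma^0_x=\prod_{x'\ne x}N_{x'}$. This is a normal subgroup of finite index in the stabilizer $\Sigma_x$ of $\tilde x$.

Let $\gamma\in\Sigma_x$. Then $\gamma h=h(h^{-1}\gamma h)$, and $h^{-1}\gamma h\in\Sigma_{xh}$. There are only finitely many cosets of $\Sigma^0_{x'}$ in $\Sigma_{x'}$ as $x'$ varies. So on $\Sigma_x^0\backslash H$, each point is joined to its $\gamma$-translate by a word of bounded length. By Corollary \ref{cor:smooth}(1), $(\gamma-1)^mv_g=0$. Since $\gamma$ acts with finite order, $(\gamma-1)v_g=0$.

{\bf Step III: the decomposition.} Identify $N_x$ with $\Lambda'$, which acts freely on $\cO$. The functions $v_g$ on $\cO$ form a cocycle. The quotient $\Lambda'\backslash\cO$ satisfies the hypothesis of Lemma \ref{lem:poisson}, with $\Z$ generated by $e_0^\lambda$. Choose representatives $\omega$ of the $\Lambda'$-orbits forming finitely many $\langle e_0^\lambda\rangle$-orbits, and put $u_x(g\omega)=v_g(\omega)$.

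Then $(g-1)u_x=v_g$ for all $g\in\Lambda'$, and $u_x$ has polynomial growth by \eqref{eq:length}. The function $\Delta u_x$ is $\Lambda'$-invariant. By Lemma \ref{lem:poisson}, we can subtract an invariant function of polynomial growth to make $u_x$ harmonic.

Now $u(h)-\sum_xu_x(\tilde xh)$ is harmonic of polynomial growth, and it factors through the virtually cyclic group $H/\prod N_x$. By Lemma \ref{lem:poisson} it is affine in $\pi$. As $\pi(h)$ is determined by $\tilde xh$, we can absorb it into one of the $u_x$.
\end{proof}

\section{One particle near a junction}\label{sec:junction}

From now on constants depend only on the frame $Y$, unless stated otherwise.

\subsection{The local graph}

Let $P_\infty$ consist of tubes $0$ and $1$, with $c$ now ranging over $\Z$, and the base junction. Put $\cP=Y\ltimes P_\infty$, and let $\cT_0,\cT_1\subset\cP$ lie over the two tubes. Extend $c$ by $c=m$ on the $m$-th neck and $c=0$ on the pin.

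Only the lamps $e_0$ and $e_2$ occur here. Let $\eta$ be the exponent of $e_2$, and $\lambda\pi$ the sum of the two exponents. Let $\cJ=\cP\times\Z$ be the $\Gamma$-set with the extra coordinate $\eta$. As $T\to\infty$, the graph $\cO$ seen from the base junction converges to $\cJ\times\Z$, with last coordinate $\pi$. We record two properties.

\begin{enumerate}
\item[(J1)] Elements of $S$ change neither $c$ nor $\eta$. At $q\in\cP$, the generator $t$ changes them by bounded amounts $w(q)$ and $b(q)$, which are constant along $t$-orbits. We have $w=0$ off the tubes and $b=0$ off $\cT_1$. In particular $c$ and $\eta$ are harmonic.
\item[(J2)] An edge of $\cP$ projects to a bounded move in $P_\infty$. Points of $\cP$ over equal or adjacent points of $P_\infty$ are joined by a word of bounded length that preserves $\eta$ and $\pi$. At any point, a word of bounded length adds $1$ to $\pi$ and changes nothing else. On $\cT_1$ the same holds for $\eta$.
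\end{enumerate}
The first follows from (F1) and \eqref{eq:flat}, since the speed of $t$ along the tracks is also a marking. The second follows from \eqref{eq:lift}, (M1) and (M2).

\begin{lem}\label{lem:pi}
Let $f^\circ$ be a function of growth $\alpha$ on $\cJ\times\Z$ such that $\Delta f^\circ$ depends only on $(y,\pi)\in Y\times\Z$. Then $f^\circ=f+F$, where $f$ is a harmonic function on $\cJ$ and $F$ depends only on $(y,\pi)$.
\end{lem}

\begin{proof}
Constants here may depend on $W$ and $f^\circ$. Harmonic functions of growth $\alpha-1$ on $\cJ$ are constant. Indeed, Corollary \ref{cor:smooth}(3) applies because $c$ is a martingale. It shows that they do not depend on $\eta$, and then its bound on the hitting time shows that they are constant on $\cP$.

By Lemma \ref{lem:poisson}, we can subtract a function of $(y,\pi)$ from $f^\circ$ to get a harmonic function of polynomial growth. By (J2) and Corollary \ref{cor:smooth}(1), it has the form $\sum_{j\le d}\pi^jf_j$, with $f_j$ defined on $\cJ$ and $f_d\ne0$, unless it is zero. Compare two points over the same $(y,\pi)$ and use the growth of $f^\circ$. This shows that $f_j$ depends only on $y$ for $j\ge2$, that $f_1$ has growth $\alpha-1$, and that $f_0$ has growth $\alpha$.

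If $d\ge2$, taking $d-2$ differences in $\pi$ gives a harmonic function $\pi^2g_2+\pi g_1+g_0$ with the same growth properties and $g_2\ne0$. Comparing powers of $\pi$ shows that $g_2$ is harmonic, hence constant, then that $g_1$ is harmonic, hence constant, and finally that $\Delta g_0$ is a non-zero constant. Fix $\eta$ and test this equation on $\cT_0$ against $\chi(c/R)$, where $\chi\ge0$ is a smooth bump supported in $(1,2)$. Since $c$ is harmonic, $\Delta\chi(c/R)=O(R^{-2})$. We get $R=O(R^{\alpha-1})$, which is absurd. So $d\le1$. Then $f_1$ is harmonic, hence constant, and we take $f=f_0$.
\end{proof}

\subsection{The drop across a neck edge}

Put $r=W^9$, and let $C_0$ be a large constant. For $3r\le r'\le4r$ define the layer
\[
\cL(r')=\{r'\le|c|\le r'+C_0,\ |\eta|\le r\log^3r\}\subset\cJ .
\]

\begin{prop}\label{prop:junction}
Let $W$ be large, and let $f$ be harmonic on $\cJ$ with $|f|\le r^2(1+|c|+|\eta|)^2$. Suppose that $|f|\le\Theta r$ on $\cL(r')$, where $\Theta\ge r^{-3}$. If $q,q'\in\cP$ are at bounded distance and $0\le c(q)=c(q')\le W$, then
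\[
|f(q,0)-f(q',0)|\le C\,\Theta\,W^{-1/4}\log^Cr .
\]
\end{prop}

\begin{proof}
Write $A\lesssim B$ for $|A|\le C\Theta B\log^Cr$, and let $\partial$ be the difference in $\eta$. All estimates are for bounded $\eta$ and $|c|\le2r$. Errors smaller than every power of $r$ are called negligible.

{\bf Step I: differences in $\eta$.} We claim that
\begin{equation}\label{eq:eta}
f\lesssim r;\qquad \partial f\lesssim1\ \text{ and }\ \partial^2f\lesssim W^{-1/2}\ \text{ on }\cT_1;\qquad \sum_{q\in\cT_1}|\partial^2f(q,\eta_q)|\lesssim1,
\end{equation}
where the $\eta_q$ are any bounded values.

Use a fixed power of $\mu$ that charges the identity, the generators and the words in (J2). Stop the walk when $|c|\ge r'$. Let $\cT_1^+$ be a neighbourhood of $\cT_1$ whose radius exceeds the range of this walk. Its points are at resistance $O(r)$ from the exit, and there are $O(r)$ of them. So, from any starting point, the expected time spent in $\cT_1^+$ is $O(r^2)$, and this time is at most $r^2\log^2r$ w.o.p. The martingale $\eta$ moves only at these times. By Azuma's inequality the walk stops in $\cL(r')$ w.o.p., with a tail in $\eta$ that makes the remaining contribution negligible. This gives $f\lesssim r$.

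Translation of $\eta$ satisfies the hypothesis of Lemma \ref{lem:smooth}, with $U$ the set over $\cT_1$. Let $\psi_k(q)=\E_q(1-1/k)^\ell$ be the probability of reaching the exit when each toss kills the walk with probability $1/k$. Since $\PP[\ell<k]\le4\psi_k$, the lemma gives
\begin{equation}\label{eq:dyadic}
|\partial^mf(q,\eta)|\le C_m\Theta r\sum_{k=2,4,8,\dots}k^{-m/2}\psi_k(q)+\text{negligible}.
\end{equation}
The killed walk is the walk on a network in which every point of $\cT_1$ is joined to a cemetery $\dagger$ by a conductance of order $1/k$. We have three bounds for $q\in\cT_1$:
\[
\sum_q\psi_k(q)\le\frac{Ck}r,\qquad \psi_k(q)\le\frac{C\sqrt k}r,\qquad \psi_k(q)\le\frac{Ck}{Wr}\quad(k\le W).
\]

For the first, note that $\Delta\psi_k$ is a constant multiple of $k^{-1}\psi_k\mathbf 1_{\cT_1}$. Test against $\chi(c/r)$, where $\chi\ge0$ is smooth, equal to $1$ on $[-2,2]$, and supported in $(-3,3)$. The Laplacian of this function has $\ell^1$ norm $O(1/r)$.

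The second is trivial for $k>r^2$. Otherwise it follows from \eqref{eq:res}. The resistance to the exit is at least $r/C$, and spreading a unit flow over $\sqrt k$ values of $c$ gives $\mathcal R(q,\dagger)\le C\sqrt k$.

For the third, the walk makes $O(k)$ visits to $\cT_1^+$ on average before being killed. An excursion from $\cT_1^+$ starts in a single neck, and crosses it with probability $O(1/D)$, by \eqref{eq:res}. So the walk crosses some neck with probability $O(k/D)$. The probability of reaching the exit without doing so is negligible. From a point near the end of a neck on $\cT_0$, a flow divided equally among the necks shows that the resistance to $\dagger$ is $O(W+D/W+k)=O(W^2)$. Hence $\psi_k\le CW^2/r$ at such a point, and $\psi_k(q)\le C(k/D)W^2/r$, as required.

Inserting the three bounds into \eqref{eq:dyadic}, and using $\psi_k\le1$ for $k>r^2$, proves \eqref{eq:eta}.

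{\bf Step II: a Green formula.} We return to the measure $\mu$. Let $q,q'$ now be any two points at bounded distance. Choose the tube nearest to $q$. Form a comb from that tube (with the pin, if it is tube $0$) by replacing the necks with infinite paths, and consider the graph $Y\ltimes\text{comb}$, with Dirichlet form $\mathcal E$. By the Riesz theorem there is $\phi$ with
\[
\mathcal E(\phi,\varphi)=\varphi(q)-\varphi(q')\qquad\text{for all $\varphi$ of finite energy.}
\]
Its energy is $O(1)$.

The gradient of $\phi$ decays exponentially, by the usual proof of Saint-Venant's principle \cite{Tou}. The graph projects with bounded fibres onto a tree. Cut an edge of the tree at distance at least $C$ from $q$. Let $U$ be the side not containing $q$, and $x_U$ a point next to the cut. Testing with $(\phi-\phi(x_U))\mathbf 1_U$ and using (J2), we see that the energy of $\phi$ in $U$ is at most $C$ times its energy within distance $C$ of the cut. So the energy in $U$ drops by a fixed factor whenever the cut is moved a fixed distance outwards. Thus $|\nabla\phi|\le Ce^{-\kappa\,\mathrm{dist}(\cdot,q)}$, with $\kappa>0$.

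In particular $\phi$ has a limit along each neck, and limits $\phi_\pm$ at the ends of the tube. Normalize $\phi_-=0$, so that $|\phi|\le C$. Testing with $c$ truncated at $\pm R$, and letting $R\to\infty$, shows that $c(q)-c(q')$ is a non-zero multiple of $\phi_+$. Hence
\begin{equation}\label{eq:vertical}
|\phi|\le Ce^{-\kappa|c-c(q)|}\qquad\text{if }c(q)=c(q').
\end{equation}

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $l$ be large. Put $\Phi=\chi((c-c(q))/l)\,\phi$, and set $\Phi=0$ beyond depth $3D/4$ in each neck. This is a finitely supported function on $\cP$.

Let $g$ be $f$ or $\partial f$, and $G=g(\cdot,\eta)$. By (J1), $G$ is harmonic off $\cT_1$. So it has a well defined flux $J_m(G)$ through the $m$-th neck, oriented towards $\cT_1$. From $\langle\Phi,\Delta G\rangle=\langle\Delta\Phi,G\rangle$ we obtain
\begin{equation}\label{eq:green}
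G(q)-G(q')=\langle\varrho,G\rangle-\langle\Phi,\Delta G\rangle+\sum_m\beta_mJ_m(G)+\text{negligible}.
\end{equation}
Here $\pm\beta_m$ is the limit of $\phi$ along the $m$-th neck, times $\chi((m-c(q))/l)$. The function $\varrho$ is the error caused by $\chi$. It is supported on the chosen tube, and $\|\varrho\|_1\le C/l$ because $c$ is harmonic. Under \eqref{eq:vertical} we have $\|\varrho\|_1\le Ce^{-\kappa l}$.

As $b$ is constant on $t$-orbits, harmonicity of $g$ gives
\[
\Delta G(x)=-\mu(t)b(x)\big(\partial g(xt,\eta)-\partial g(xt^{-1},\eta)\big)+O(\partial^2_*g(x)).
\]
Here $\partial^2_*g(x)$ is zero if $b(x)=0$, and otherwise it is the maximum of $|\partial^2g(xt^{\pm1},\eta')|$ over $|\eta'-\eta|\le C$. Let $\operatorname{Lip}$ denote the largest difference between points of $\cT_1$ at bounded distance. The first term can be estimated directly, or after summation by parts using $\sum_{\cT_1}|\nabla\Phi|\le C$. Therefore
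\begin{equation}\label{eq:source}
|\langle\Phi,\Delta G\rangle|\le C\sum_{\cT_1}|\Phi|\,\partial_*^2g+C\min\Big\{\sup_{\cT_1}|\partial g|,\ \operatorname{Lip}(\partial g)\sum_{\cT_1}|\Phi|\Big\},
\end{equation}
with the suprema taken near the support of $\Phi$.

{\bf Step III: the current is shared.} Let $G=f(\cdot,\eta)$ and $J_*=\max_m|J_m(G)|$. Let $G_*$ be the largest change of $G$ across an edge with $|c|\le2W$. Taking $l=r/2$ in \eqref{eq:green}, and using \eqref{eq:eta} and \eqref{eq:source},
\[
G_*\le C\Theta\log^Cr+CWJ_* .
\]
The function $G$ is harmonic on $\cT_0$ and the necks. Testing against a smooth function of $c/r$, set to zero beyond the middle of the necks, gives $\sum_mJ_m(G)\lesssim1$.

The necks are isomorphic. The difference between the restrictions of $G$ to two of them is harmonic, and it is $O(WG_*)$ near both ends, hence everywhere. By Caccioppoli's inequality its energy on the middle third is $O(W^2G_*^2/D)$. Its flux is the same across $D/3$ consecutive cuts, so that flux is $O(WG_*/D)$. Thus
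\[
J_*\le C\Theta W^{-1}\log^Cr+CWG_*/D .
\]
Since $D=W^3$, the two inequalities give $J_*\lesssim W^{-1}$. This holds for all bounded $\eta$, so it also holds for the fluxes of $\partial f$.

{\bf Step IV: conclusion.} Apply \eqref{eq:green} to $g=\partial f$, with $q,q'\in\cT_1$, $|c(q)|\le r$ and $l=W^{1/4}$. Only $O(l)$ of the $\beta_m$ are non-zero. By \eqref{eq:eta}, \eqref{eq:source} and Step III,
\[
\operatorname{Lip}(\partial f)\lesssim l^{-1}+lW^{-1/2}+W^{-1/2}+lW^{-1}\le CW^{-1/4}.
\]
Finally take $g=f$, $l=r/4$, and $q,q'$ as in the statement. By \eqref{eq:vertical}, the sums $\sum_{\cT_1}|\Phi|$ and $\sum_m|\beta_m|$ are bounded, and $\varrho$ is negligible. Using the second term of the minimum in \eqref{eq:source},
\[
f(q,0)-f(q',0)\lesssim W^{-1/2}+W^{-1/4}+W^{-1}.\qedhere
\]
\end{proof}

\section{Harmonic functions on the chain group}\label{sec:final}

\subsection{Moving many particles at once}

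Write points of $\Omega$ near the base junction with $\pi=0$ as $(p,\eta)$. An \textbf{inner point} is a point $(p,0)$ with $p$ in a neck of the base junction but not on a tube. We take $T$ large in terms of $W$.

\begin{lem}\label{lem:transport}
Let $x_1,\dots,x_m$ be distinct inner points. Let $p_1,\dots,p_m$ be distinct points on one track of tube $0$ or $1$, and suppose that $|c(p_k)|,|\eta_k|\le r\log^3r$. Then some $n\in N$ with $|n|\le Cr\log^3r$ sends each $x_k$ to $(p_k,\eta_k)$ and fixes the other inner points.
\end{lem}

\begin{proof}
We have $m=O(W^4)$. By Lemma \ref{lem:cycles} and (M1), a $3$-cycle on points with $\eta=0$ and $|c|\le m+W$ has length $O(W^4)$. So $m$ such cycles have total length $O(r)$.

Let $v$ be an element as in (M1) or (M2). It fixes $o_1$ and the inner points. If $\gamma_k$ is the $3$-cycle $(x_k\;p'_k\;o_1)$, then $v^{-j}\gamma_kv^{j}$ is the $3$-cycle $(x_k\;p'_kv^{j}\;o_1)$. Given exponents $j_k$, multiply the elements $v^{-j_k}\gamma_kv^{j_k}$ in increasing order of $j_k$. The powers of $v$ telescope, so the product has length $O(r+\max|j_k|)$. If the points $p'_kv^{j_k}$ lie in different particles, the product sends each $x_k$ to $p'_kv^{j_k}$ and fixes the other inner points.

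First use this with $v$ from (M2), $p'_k=(1,i_1,k)$ and $j_k=\eta_k$, and then move each particle back to its position in the neck by a $3$-cycle. The lamp of $x_k$ is now $\eta_k$. Then use it with $v$ from (M1), with every $p'_k$ equal to the point $c=0$ of the target track, and $j_k=c(p_k)$.
\end{proof}

\subsection{Neck generators}

\begin{prop}\label{prop:neck}
For $y\in Y$, $a\in A_2\cup A_3\cup A_4$ and large $W$,
\[
\limsup_{T\to\infty}\ \sup_{u\in\BB(H)}|u(a_{[y]})|\le CW^{-1/8}.
\]
\end{prop}

\begin{proof}
Say $a\in A_i$. By Proposition \ref{prop:add}, $u(a_{[y]})$ is the sum of the differences $u_x(\tilde xa_{[y]})-u_x(\tilde x)$, as $\tilde x$ runs over the $A_i$-links of the base junction over $y$. Within one link we may subtract the same function from all five $u_x$, because $a$ permutes the link. We subtract $u_{x'}$, for one chosen point $\tilde x'$ of the link. This leaves four families of disjoint pairs $(x_k,x'_k)$, $k\le m$, with $m\le WD$. For each family we must bound
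\begin{equation}\label{eq:goal}
\sum_k|f_k(\tilde x_ka_{[y]})-f_k(\tilde x_k)|,\qquad f_k=u_{x_k}-u_{x'_k}.
\end{equation}

For a set $I$ of indices of even size, Lemma \ref{lem:cycles} and \eqref{eq:lift} give $\gamma\in H$ of length $O(r)$ that interchanges $\tilde x_k$ and $\tilde x'_k$ for $k\in I$ and fixes the other particles pointwise. For every $h\in H$,
\[
u(\gamma h)-u(h)=\sum_{k\in I}\big(f_k(\tilde x'_kh)-f_k(\tilde x_kh)\big).
\]
So the right side is $O((r+|h|)^\alpha)$. The same bound holds when $|I|$ is odd, provided that $h$ leaves two further particles over $y$ at inner points. Indeed, include these two as an extra pair, and average over $h$ and a modification of $h$, costing $O(r)$ letters, that interchanges their final positions. The extra term cancels.

Fix distinct inner points $\omega_k$, leaving room for $m+2$ more. For a point $(y',\omega)$ of $\cO$, let $f_k^\circ(y',\omega)$ be $f_k(y',\omega)$ minus the value of $f_k$ at the point over $y'$ with position $\omega_k$, with $\eta=0$, and with the same $\pi$ as $\omega$. Then $\Delta f_k^\circ$ depends only on $(y',\pi)$.

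We let $h$ begin with a permutation of length $O(r)$ that puts each $x'_k$ at $\omega_k$, and the $x_k$ and the extra pair at other inner points. Take $I=\{k\}$, and move $x_k$ to any chosen point using \eqref{eq:lift} and $3$-cycles. (If that point has the same position as $\omega_k$, compare both with a third point.) We get
\begin{equation}\label{eq:crude}
|f_k^\circ|\le C(r+|c|+|\eta|+|\pi|)^\alpha
\end{equation}
on any fixed neighbourhood of the base junction, once $T$ is large.

Next put $r_k=3r+2C_0k$, so that the layers $\cL(r_k)$ are disjoint. Choose a point of $\cL(r_k)$, with $\pi=0$, at which $|f_k^\circ|$ attains its maximum $M_k$ over this layer. Divide the indices into boundedly many classes, according to the sign of $f^\circ_k$ there, the $Y$-coordinate, the tube and the track. For each class $I$, Lemma \ref{lem:transport} and \eqref{eq:lift} give an element $h$ of length $O(r\log^3r)$ that takes all the $\tilde x_k$, $k\in I$, to the chosen points. Therefore
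\begin{equation}\label{eq:sum}
\sum_kM_k\le C(r\log^3r)^\alpha .
\end{equation}

Now let $T\to\infty$ along a sequence of functions $u$ that realizes the $\limsup$. By \eqref{eq:crude} we may assume that each $f_k^\circ$ converges pointwise on $\cJ\times\Z$. The bounds \eqref{eq:crude} and \eqref{eq:sum} pass to the limit. By Lemma \ref{lem:pi}, $f_k^\circ=g_k+F_k(y',\pi)$ with $g_k$ harmonic on $\cJ$.

At points in the middle of $\cL(r_k)$, harmonicity of $g_k$ shows that the Laplacian of $F_k(\cdot,0)$ on the connected graph $Y$ is at most $2M_k$ in absolute value. So, after adjusting by a constant, $|F_k(\cdot,0)|\le CM_k$. Proposition \ref{prop:junction} then applies to $g_k$, with $\Theta=CM_k/r+r^{-3}$.

The two points in the $k$-th term of \eqref{eq:goal} are at bounded distance and have the same coordinates $y$, $c$, $\eta$ and $\pi$. So in the limit \eqref{eq:goal} is at most
\[
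CW^{-1/4}r^{\alpha-1}\log^Cr=CW^{-0.16}\log^Cr\le CW^{-1/8}.\qedhere
\]
\end{proof}

\subsection{All generators}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose that the proposition fails for $Y$ and $\epsilon$. For each large $W$, choose $T$ so large that the supremum in Proposition \ref{prop:neck} is $O(W^{-1/8})$, and choose $u_W\in\BB(H)$ with $\max_{a\in S}|u_W(a)|>\epsilon$. Let $u\in\BB(\Gamma)$ be a subsequential limit. It does not vanish identically on $S$.

Let $g\mapsto\bar g$ be the endomorphism of $\Gamma$ that kills $A_2,A_3,A_4$ and fixes $t$ and $A_1$. By (F2) there is $s\in\Gamma$ with $ys=yt$ and $\tau(y,s)=\overline{\tau(y)}$ for all $y\in Y$. If $\tau(y)\in\Gamma_1$, then $\overline{\tau(y)}=\tau(y)$. Otherwise $\tau(y)=va$, with $v\in V_i$, $a\in A_i$ and $i\ge2$. In that case $v$ acts on $\Omega$ as $t^\lambda=\overline{\tau(y)}$, and this commutes with $a$ there. So in every group $H$ we have $t^{\pm1}=s^{\pm1}\gamma_\pm$, where $\gamma_\pm$ are fixed products of elements of the kind treated in Proposition \ref{prop:neck}.

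For fixed $h$, the function $u_W(h\,\cdot)-u_W(h)$ is a bounded multiple of an element of $\BB(H)$. Hence $u(ht^{\pm1})=u(hs^{\pm1})$ for all $h\in\Gamma$. So the restriction of $u$ to $\bar\Gamma=\langle s,S\rangle$ is harmonic for the measure obtained from $\mu$ by replacing $t$ with $s$.

For $h\in\bar\Gamma$, all the elements $\tau(y,h)$ lie in $\Gamma_1$. So $\bar\Gamma$ acts on $Y\times K\times\Z^3$, an infinitely long copy of tube $1$ over $Y$, whose last coordinates are $c$ and the exponents of $e_0$ and $e_2$. An element that acts trivially there acts trivially on every tube and junction of $Y\ltimes\Omega$, for all $W$ and $T$. Therefore $u|_{\bar\Gamma}$ factors through a subgroup $Q$ of the virtually abelian group $\Z^3\wr\mathrm{Sym}(Y\times K)$, and it has growth $\alpha$ on $Q$.

By Corollary \ref{cor:smooth}(2), $u$ is linear on the translation subgroup $Q\cap(\Z^3)^{Y\times K}$. Extend it to a real linear form on $(\Z^3)^{Y\times K}$. For $h\in Q$, let $u'(h)$ be the value of this form on the vector of displacements under $h$ of the points of $Y\times K\times\{0\}$. Elements of $S$ cause no displacement, and by \eqref{eq:flat} the displacement caused by $s$ is constant along $s$-orbits. So $u'$ is harmonic and vanishes on $S$. By the restriction principle $u=u'$ on $Q$, a contradiction.
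\end{proof}

This completes the proofs of Theorems \ref{thm:quot} and \ref{thm:main}.

\end{document}
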